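\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}

\title{The Benjamin--Ono equation with bounded initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Benjamin--Ono equation on the line without decay or periodicity assumptions. We prove that it is globally wellposed in the Sj\"ostrand class $M^{\infty,1}$, for data of any size, and that the sup norm of the solution grows at most linearly in time. Uniqueness holds among all bounded distributional solutions. In particular, every almost periodic datum in that class has a global evolution which is almost periodic in space, whatever its frequencies are.\par
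Finally we construct global weak solutions for bounded data with H\"older exponent greater than $1/2$, and we show that the underlying estimate fails for the exponent $1/2$.
\end{abstract}
\maketitle

\section{Introduction}
The Benjamin--Ono equation \cite{benjamin,ono}
\begin{equation}\label{BO}
\begin{cases}
\partial_t u=\partial_x(|D|u-u^2)\\
u(0)=u_0,
\end{cases}
\end{equation}
where $u(t,x)$ is real-valued, $t,x\in\R$ and $D=-i\partial_x$, describes long internal waves in deep fluids. Its global theory rests on conserved integrals such as $\int u^2\,dx$, which are infinite for a general bounded datum. This reflects a real danger. Waves of frequency $\xi$ travel with speed $2|\xi|$, so that waves issuing from infinitely many distant regions may meet at the same place and time. Thus even the linearized flow is unbounded on $L^\infty$.

Modulation spaces \cite{fei} provide a substitute for $L^\infty$. Fix an even function $0\leq\sigma\in C_0^\infty(-1,1)$ with $\sum_{k\in\Z}\sigma(\cdot-k)=1$, and set
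\[
\Box_k=\sigma(D-k),\qquad a_k(f)=\|\Box_kf\|_{L^\infty},\qquad \|f\|_{M^{\infty,q}}=\|(a_k(f))_{k\in\Z}\|_{\ell^q}.
\]
The space $M^{\infty,1}\subset L^\infty$ is the Sj\"ostrand class \cite{sjostrand}, and it is preserved by the free Schr\"odinger group \cite{bgor}. It contains the H\"older spaces $C^r_b(\R)$, $r>1$, and all the sums $\sum c_je^{i\lambda_jx}$ with $\lambda_j\in\R$, $\sum|c_j|<\infty$. Its elements need not be differentiable.

For decaying or periodic data the problem \eqref{BO} is well understood. After the smooth theory (see \cite{abfs}), global wellposedness was proved in $H^1(\R)$ \cite{tao}, in $L^2$ on the line and on the circle \cite{ik,molinet}, and eventually in $H^s$, $s>-1/2$, in both settings \cite{gkt,klv}. G\'erard \cite{gerard} found an explicit formula for these solutions; see also \cite{chen,klv}.

Much less is known for other bounded data. Those with square integrable derivative, such as bores, were treated in \cite{gallo,ils}. For quasi-periodic data, local solutions were constructed in \cite{aa,papenburg}. Closest to our setting is the work of Zhao \cite{zhao}, who obtained local wellposedness and propagation of almost periodicity in uniformly local Sobolev spaces of order $s>3/2$, leaving global existence open.

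For integrable equations whose Lax operator is a differential operator, the global problem has seen much progress. Kotani \cite{kotani} solved the KdV equation for smooth almost periodic data, and Chapouto, Killip and Vi\c san \cite{ckv} proved uniqueness of its bounded solutions. Very recently Klaus \cite{klaus} proved global wellposedness of the defocusing cubic Schr\"odinger equation in $M^{\infty,1}$, and Kotani, Wang, Xu and Zhang \cite{kwxz} treated both signs for smoother data. The Lax operator of \eqref{BO} is instead nonlocal: it involves the Szeg\H o projection, which is unbounded on $L^\infty$. As far as we know, global existence for general bounded data was open for \eqref{BO} at every level of smoothness.

The purpose of this paper is to settle that problem. Here is a simplified version of the results; the complete statements are in Section 2.

\begin{theorem}\label{intro1}
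For every real $u_0\in M^{\infty,1}$ the problem \eqref{BO} has a global solution $u\in C(\R,M^{\infty,1})$, which depends continuously on $u_0$. It is the only distributional solution that is bounded on bounded time intervals. Moreover, with an absolute constant $C$,
\begin{equation}\label{sup}
\|u(t)\|_{L^\infty}\leq CN_0(1+N_0^2|t|),\qquad N_0=1+\|u_0\|_{M^{\infty,1}}.
\end{equation}
\end{theorem}

\begin{theorem}\label{intro2}
If in addition $u_0$ is almost periodic in the sense of Bohr, so is $u(t)$ for every $t\in\R$, with the same frequency module.
\end{theorem}

No condition is imposed on the number of frequencies or on their arithmetic nature. Even locally in time Theorem \ref{intro1} goes beyond the results quoted above, since no derivative of the datum is required and uniqueness is unconditional.

The proof uses an idea of Cordero, Nicola and Rodino \cite{cnr}, developed for Schr\"odinger equations with rough Hamiltonians. They move each wave packet along the classical flow of the principal part. The Sj\"ostrand condition makes the error an operator whose phase space matrix is dominated by an integrable convolution kernel (cf.\ \cite{grochenig}), and such errors can be removed by iteration. In \cite{cnr} this gives local solutions of semilinear equations.

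We apply this scheme to an auxiliary \emph{linear} problem. G\'erard's formula expresses $u(t)$ through the resolvent of the operator on the Hardy space with the rough Hamiltonian
\begin{equation}\label{ham}
x-2t\xi+2tu_0(x),
\end{equation}
in which $t$ is a parameter. We let this resolvent act on $u_0$ by transport along the flow of $x-2t\xi$, and we iterate in the rough term. The result is a vector in $L^2$ with summable frequency blocks, although $u_0$ does not decay. The unitary operators of the Lax pair map it to a difference quotient of the Szeg\H o projection of $u(t)$. Hence the projection is only ever used in $L^2$, and one arrives at an inequality for $\|u(t)\|_{L^\infty}$ with a sublinear right-hand side. For uniqueness we follow the general strategy of \cite{ckv}, in which a resolvent quantity is evaluated on regularized solutions. The quantity itself is different, and again comes from \eqref{ham}.

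Section 2 fixes the notation and contains the precise statements. Section 3 collects the facts we need on the Lax operator, and Section 4 studies the resolvent of \eqref{ham}. The main theorems are proved in Section 5. In Section 6 we consider rougher data.

\section{Notation and statement of the results}
We set $\widehat f(\xi)=\int e^{-ix\xi}f(x)\,dx$, and we call the support of $\widehat f$ the spectrum of $f$. The symbol $\|\cdot\|$ denotes the norm of $L^2(\R)$ or the operator norm, and $\la\cdot,\cdot\ra$ is linear in the first argument. The space $L^2_{ul}$ is normed by $\sup_{x_0}\|f\|_{L^2(x_0,x_0+1)}$. Throughout,
\[
z=x_0+iy,\qquad x_0\in\R,\quad y>0.
\]

\subsection{Operators on the Hardy space \cite{gerard}}
Let $L^2_+$ be the space of $L^2$ functions with spectrum in $[0,\infty)$, let $\Pi$ be the orthogonal projection onto it, and let $H^n_+=H^n\cap L^2_+$. The holomorphic extension of $f\in L^2_+$ is
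\[
f(z)=\la f,g_z\ra,\qquad g_z(x)=\frac{i}{2\pi(x-\bar z)},\qquad \|g_z\|=(4\pi y)^{-1/2}.
\]
The Poisson integral $\cP w(z)=\frac y\pi\int w(x)|x-z|^{-2}dx$ of $w\in L^2_{ul}$ is harmonic, so its values for large $y$ determine $w$. For real $w\in L^2$ we have $w=2\re\Pi w$ and $\cP w(z)=2\re\Pi w(z)$.

For real $v\in L^\infty$ we define on $L^2_+$
\[
T_vf=\Pi(vf),\qquad L_v=D-T_v.
\]
The Lax operator $L_v$ is self-adjoint with domain $H^1_+$.

The operators $S_sf=\Pi(e^{-isx}f)$, $s\geq0$, form a contraction semigroup on $L^2_+$. Let $G_s=i(S_s-1)/s$, and $Gf=\lim_{s\downarrow0}G_sf$ when the limit exists. Thus $G$ acts as $i\partial_\xi$ on the functions with $\widehat f|_{(0,\infty)}\in H^1(0,\infty)$. For these we set $I_+f=\widehat f(0^+)$. On the Fourier side one checks that, for $f\in L^2(\R)$,
\begin{gather}
(G-z)^{-1}\Pi f=i\int_0^\infty e^{isz}S_s\Pi f\,ds=\Pi\Big(\frac{f}{x-z}\Big)=\frac{\Pi f(x)-\Pi f(z)}{x-z},\label{resG}\\
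I_+(G-z)^{-1}\Pi f=2\pi i\,\Pi f(z).\label{trace}
\end{gather}
We quantize \eqref{ham} as the closed operator
\[
A_{t,v}=e^{-itD^2}Ge^{itD^2}+2tT_v.
\]
Let $\cC$ be the set of $f\in L^2_+$ such that $\widehat f|_{[0,\infty)}$ is smooth with compact support. It is a core for $G$ and is invariant under $e^{itD^2}$. Hence it is a core for $A_{t,v}$, and $A_{t,v}=G-2tL_v$ on $\cC$. The functional $I_+=I_+e^{itD^2}$ is defined on the domain of $A_{t,v}$ and is continuous for the graph norm.

\subsection{Modulation spaces \cite{fei}}
By a \emph{weight} we mean an even function $m:\Z\to[1,\infty)$, nondecreasing in $|k|$, such that $m(2k)\leq C_mm(k)$. An example is $(1+|k|)^s$, $s\geq0$. We write
\[
\|b\|_{\ell^1_m}=\sum_km(k)|b_k|,\qquad \|f\|_{M_m}=\|(a_k(f))\|_{\ell^1_m},
\]
and $M=M^{\infty,1}$ when $m\equiv1$. Note that $\|f\|_{L^\infty}\leq\|f\|_M$, and that $a_{-k}(f)=a_k(f)$ for real $f$. With $\nu=\log_2C_m$ we have $m(nk)\leq C_mn^\nu m(k)$ for $n\geq1$. Therefore $m$ grows at most polynomially, $H^\infty\subset M_m$, and
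\begin{equation}\label{tame}
\|b^1*\dots*b^n\|_{\ell^1_m}\leq C_mn^\nu\sum_{i=1}^n\|b^i\|_{\ell^1_m}\prod_{l\neq i}\|b^l\|_{\ell^1}.
\end{equation}

We shall use the following form of the frequency envelope device (cf.\ \cite{tao}):
\begin{equation}\label{better}
\text{a compact subset of $M_m$ is bounded in some $M_{m'}$ with }\lim_{|k|\to\infty}\frac{m'(k)}{m(k)}=\infty.
\end{equation}
Indeed, choose positive integers $K_{i+1}\geq2K_i$ such that $\sum_{|k|\geq K_i}m(k)a_k(f)\leq2^{-i}$ on the given set. Then $m'(k)=m(k)(1+\#\{i:K_i\leq|k|\})$ is a weight with the required property.

Let $\beta=\widehat\sigma/\widehat\sigma(0)$. We approximate a real $u_0\in L^\infty$ by the real Schwartz functions
\begin{equation}\label{approx}
u_{0,n}=\beta(\cdot/n)\,\sigma(D/n)u_0,\qquad n\geq1.
\end{equation}
They converge to $u_0$ almost everywhere. Since $\beta(\cdot/n)$ has spectrum in $[-1,1]$,
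\begin{equation}\label{approx2}
\|u_{0,n}\|_{L^\infty}\lesssim\|u_0\|_{L^\infty},\qquad a_k(u_{0,n})\lesssim\sum_{|j-k|\leq2}a_j(u_0).
\end{equation}

\subsection{Statement of the results}
For $\varphi\in\cS(\R)$ we have $|D|\varphi'=O(|x|^{-3})$ at infinity, so the following definition makes sense.

\begin{definition}
A \emph{solution} of \eqref{BO} on an interval $I\ni0$ is a measurable map $t\mapsto u(t)\in L^2_{loc}(\R;\R)$, bounded in $L^2_{ul}$ on compact subintervals, such that
\begin{equation}\label{weak}
\int(u(t)-u_0)\varphi\,dx=\int_0^t\!\!\int\big(u^2\varphi'-u\,|D|\varphi'\big)\,dx\,ds,\qquad t\in I,\ \varphi\in\cS(\R).
\end{equation}
It is \emph{bounded} if $\|u(t)\|_{L^\infty}$ is bounded on compact subintervals.
\end{definition}

Bounded solutions are weak-$*$ continuous in $L^\infty$. For real $u_0\in H^\infty(\R)$ there is a unique solution $u\in C^\infty(\R,H^\infty)$, see \cite{abfs}. We call it a \emph{smooth solution} and write $u(t)=\cU_tu_0$.

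\begin{theorem}\label{main}
Let $m$ be a weight. For every real $u_0\in M_m$ there is a solution $u\in C(\R,M_m)$ of \eqref{BO}. For every $T>0$ the map $u_0\mapsto u\in C([-T,T],M_m)$ is continuous, and bounded on bounded sets. Moreover \eqref{sup} holds, and
\begin{equation}\label{Mgrowth}
\|u(t)\|_{M}\leq C(\|u_0\|_M)\,(1+|t|)^{3/2}\log(2+|t|).
\end{equation}
\end{theorem}

Taking $m(k)=(1+|k|)^s$ for every $s$, we see that data which are bounded with all their derivatives have global classical solutions with the same property. We do not claim that the powers of $|t|$ in \eqref{sup} and \eqref{Mgrowth} are optimal.

\begin{theorem}\label{unique}
Two bounded solutions of \eqref{BO} on the same interval, with the same datum $u_0\in L^\infty$, coincide.
\end{theorem}

\begin{theorem}\label{ap}
Let $u_0\in M$ be real and almost periodic. Then $u(t)$ is almost periodic for every $t$, with the same frequency module as $u_0$. If $u_0(x)=U_0(\lambda x)$, where $U_0\in C(\mathbb T^d)$ and $\lambda\in\R^d$ has rationally independent components, then $u(t,x)=U(t,\lambda x)$ with $U\in C(\R\times\mathbb T^d)$.
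\end{theorem}

\section{Preliminary estimates}
For $k\in\Z$ and real $v\in M$, consider on $L^2_+$ the spectral projections
\[
Q_k=\mathbf 1_{[k,k+1)}(D),\qquad E^v_k=\mathbf 1_{[k,k+1)}(L_v).
\]
The product $\Box_jv\cdot Q_lf$ has spectrum in $[j+l-1,j+l+2]$. Hence $T_v$ is dominated by a convolution:
\begin{equation}\label{toeplitz}
\|Q_kT_vQ_l\|\leq\alpha_{k-l},\qquad\alpha_j:=\sum_{|i-j|\leq1}a_i(v),\qquad\|\alpha\|_{\ell^1}=3\|v\|_M.
\end{equation}
The next lemma says that $E_k^v$ is almost diagonal with respect to the $Q_l$. It will be essential that the norms of $v$ in $M$ and $M_m$ enter only through a logarithm, or with a small coefficient.

\begin{lemma}\label{diag}
Let $v\in M$ be real and $\mu_j=\mu^v_j=\sup_{|k-l|=|j|}\|E^v_kQ_l\|$, $j\in\Z$. Then
\begin{equation}\label{mu1}
\|\mu\|_{\ell^1}\lesssim(1+\|v\|_{L^\infty})\log(2+\|v\|_M).
\end{equation}
For every weight $m$ there is $C>0$ such that, if $v\in M_m$ and $J\geq C(1+\|v\|_M)$ is an integer,
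\begin{equation}\label{mum}
\|\mu\|_{\ell^1_m}\leq C\big(m(J)+J^{-1}\|v\|_{M_m}\big)\|\mu\|_{\ell^1}.
\end{equation}
\end{lemma}
\begin{proof}
The operator $X=E^v_kQ_l$ satisfies
\[
(k-l)X=X(D-l-\tfrac12)-(L_v-k-\tfrac12)X-E^v_kT_vQ_l .
\]
Each of the first two terms on the right has norm at most $\|X\|/2$. The last one has norm at most $\|v\|_{L^\infty}$. Inserting $\sum_nQ_n$ and using \eqref{toeplitz}, its norm is also at most $(\mu*\alpha)_{k-l}$. The sequences $\mu$ and $\alpha$ are even, so with $\Lambda=1+\|v\|_{L^\infty}$ we get
\begin{equation}\label{rec}
\mu_j\leq\min(1,\Lambda/|j|),\qquad\quad\mu_j\leq\frac2{|j|}(\mu*\alpha)_j\quad\text{if }|j|\geq2.
\end{equation}
The first bound gives $\|\mu\|_{\ell^2}\lesssim\Lambda^{1/2}$ and $\sum_{|j|\leq J}\mu_j\lesssim\Lambda\log J$ for $J\geq2$. By the inequalities of Cauchy--Schwarz and Young, the second one gives
\[
\sum_{|j|>J}\mu_j\lesssim J^{-1/2}\Lambda^{1/2}\|v\|_M.
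\]
The choice $J=(2+\|v\|_M)^2$ proves \eqref{mu1}.

From \eqref{rec} and \eqref{tame} we also have
\[
\|\mu\|_{\ell^1_m}\leq m(J)\|\mu\|_{\ell^1}+\frac{C'}J\big(\|\mu\|_{\ell^1_m}\|v\|_M+\|\mu\|_{\ell^1}\|v\|_{M_m}\big),
\]
where $C'$ depends only on upper bounds for $C_m$ and $m(1)$. Apply this to the bounded weight $\min(m,n)$, for which all the terms are finite. For $J\geq2C'\|v\|_M$ the term with $\|\mu\|_{\ell^1_m}$ on the right is absorbed. Letting $n\to\infty$ gives \eqref{mum}.
\end{proof}

The Lax pair for \eqref{BO} goes back to \cite{bk,nakamura}. We use it in the following form \cite{gerard}. If $u$ is a smooth solution, the operators
\[
B(t)=i\big(T_{|D|u(t)}-T_{u(t)}^2\big)
\]
are bounded and skew-adjoint, and the unitary solution of $V'=BV$, $V(0)=1$, satisfies $L_{u(t)}=V(t)L_{u_0}V(t)^*$.

The identities below are due to G\'erard and make up the proof of his explicit formula; see also \cite{klv} for the generator $P$. Since we need them separately, we include a proof.

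\begin{proposition}\label{lax}
Let $u$ be a smooth solution. The unitary operators $W(t)=V(t)e^{itL_{u_0}^2}$ satisfy
\begin{itemize}
\item[(1)] $W(t)^*L_{u(t)}W(t)=L_{u_0}$;
\item[(2)] $W(t)\Pi u_0=\Pi u(t)$;
\item[(3)] $W(t)^*GW(t)=A_{t,u_0}$;
\item[(4)] $I_+W(t)=I_+$ on the domain of $A_{t,u_0}$.
\end{itemize}
\end{proposition}
\begin{proof}
Property (1) is clear. It implies that $W(t)$ is bounded on $H^2_+$, the domain of $L_{u(t)}^2$, locally uniformly in $t$. On this space $\partial_tW=PW$, with the skew-symmetric operator
\[
P=B+iL_u^2=i(D^2-DT_u-T_uD+T_{|D|u}).
\]
For $\xi>0$ this reads
\begin{equation}\label{P}
\widehat{Pf}(\xi)=i\xi^2\widehat f(\xi)-\frac i\pi\int_0^\infty\min(\xi,\eta)\,\widehat u(\xi-\eta)\widehat f(\eta)\,d\eta.
\end{equation}
Take $f=\Pi u$ and symmetrize under $\eta\mapsto\xi-\eta$. The right-hand side becomes $i\xi^2\widehat u-i\xi\widehat{u^2}$. Thus $\partial_t\Pi u=P\Pi u$, so $\la\Pi u(t),W(t)f\ra$ is constant for $f\in H^2_+$. This is (2).

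From \eqref{P} we get
\[
[S_s,P]f=i(2sL_u+s^2)S_sf+f_s,\qquad\widehat{f_s}(\xi)=-\frac i\pi\int_0^s\eta\,\widehat u(\xi+s-\eta)\widehat f(\eta)\,d\eta,
\]
and $\|f_s\|\lesssim s^{3/2}\|u\|\|f\|$. Hence $[G_s,P]f\to-2L_uf$ as $s\downarrow0$, with a bound by $C\|f\|_{H^1}$. For $f\in\cC$, dominated convergence and (1) give
\[
W(t)^*G_sW(t)f-G_sf=\int_0^tW^*[G_s,P]Wf\,dt'\longrightarrow-2tL_{u_0}f.
\]
So $W(t)^*GW(t)$ agrees with $A_{t,u_0}$ on the core $\cC$, and therefore extends it. The two operators are equal, because for large $y$ the point $z$ lies in the resolvent set of both.

Finally, \eqref{P} gives $|s^{-1}\int_0^s\widehat{Pf}\,d\xi|\leq Cs\|f\|$ for $s\leq1$. It follows that
\[
s^{-1}\int_0^s\big(\widehat{W(t)f}-\widehat f\,\big)\,d\xi\to0,\qquad f\in\cC.
\]
This proves (4) on $\cC$, and the general case follows by continuity in the graph norm.
\end{proof}

\section{A class of resolvents with rough Hamiltonians}
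In this section $v$ is real and
\begin{equation}\label{adm}
\|v\|_{L^\infty}\leq N,\qquad y\geq1+|t|(1+24N).
\end{equation}
The resolvent of the principal part of \eqref{ham} on the whole line is
\[
\cR=(x-2tD-z)^{-1}=e^{-itD^2}(x-z)^{-1}e^{itD^2}.
\]
It acts on $\cS'(\R)$, and on $L^2(\R)$ with norm at most $1/y$. By \eqref{resG},
\begin{equation}\label{R0}
R^0:=(A_{t,0}-z)^{-1}=i\int_0^\infty e^{isz}\,e^{-itD^2}S_se^{itD^2}\,ds,
\end{equation}
and $R^0\Pi=\Pi\cR$ on $L^2(\R)$. The operator $e^{-itD^2}S_se^{itD^2}$ sends $\widehat f$ to $e^{it(2s\xi+s^2)}\widehat f(\xi+s)$, $\xi>0$. It thus moves wave packets along the Hamiltonian flow $(x,\xi)\mapsto(x-2ts,\xi-s)$, and absorbs them at $\xi=0$. In particular,
\begin{equation}\label{r}
\|Q_kR^0Q_l\|\leq r_{k-l},\qquad r_j:=\int_{s>0,\ |s+j|<1}e^{-sy}\,ds,
\end{equation}
with $\|r\|_{\ell^1}\leq2/y$ and $r_j\lesssim e^{-|j|}$.

Since $\|2tR^0\|\|T_v\|\leq1/2$, Neumann series give
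\begin{equation}\label{R}
R:=(A_{t,v}-z)^{-1}=(1+2tR^0T_v)^{-1}R^0=R^0(1+2tT_vR^0)^{-1}.
\end{equation}
We first give a meaning to $R^0\Pi v$ when $v$ does not decay.

\begin{lemma}\label{free}
Let $v\in M^{\infty,2}$ and $p_j(x)=(x-2tj-z)^{-1}$. Then
\begin{gather}
\|\cR\Box_jv\|\lesssim\|p_j\Box_jv\|+\|p_j(D-j)\Box_jv\|\lesssim y^{-1/2}a_j(v),\label{free1}\\
\|Q_k\Pi\cR\Box_jv\|\lesssim e^{-|k-j|}\|\cR\Box_jv\|.\label{free2}
\end{gather}
Consequently $h(v):=\sum_j\Pi\cR\Box_jv$ converges in $L^2_+$, and $\|h(v)\|\lesssim y^{-1/2}\|v\|_{M^{\infty,2}}$. If $v\in L^2$, then $h(v)=R^0\Pi v$.
\end{lemma}
\begin{proof}
Let $f=\Box_jv$. Freezing the frequency at $j$, we have
\[
(x-2tD-z)(p_jf)=f-2t(D-j)(p_jf),
\]
so that $\cR f=p_jf+2t\cR(D-j)(p_jf)$. The first inequality in \eqref{free1} follows, because $|t|\leq y$ and $|p_j'|\leq|p_j|$. The second one follows from $\|p_j\|^2=\pi/y$ and Bernstein's inequality.

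Next, $w=e^{itD^2}f$ has spectrum in $[j-1,j+1]$, and $w/(x-z)=e^{itD^2}\cR f$ is in $L^2$. For $n\geq0$,
\[
\frac{w}{x-z}=i\int_0^ne^{is(z-x)}w\,ds+e^{in(z-x)}\frac w{x-z}.
\]
The last term has norm $e^{-ny}\|\cR f\|$. The first is therefore in $L^2$, and it has spectrum in $[j-1-n,j+1]$. We obtain \eqref{free2} by taking $n=j-k-2$ if $k\leq j-2$, and $n\to\infty$ if $k\geq j+1$. The cases $k=j-1,j$ are trivial. The assertions on $h(v)$ follow from Young's inequality in $\ell^2$ and from $R^0\Pi=\Pi\cR$.
\end{proof}

We now set $g_{t,z}=e^{-itD^2}g_z$ and introduce the vectors
\begin{equation}\label{psiphi}
\psi_{t,z}(v)=(1+2tR^0T_v)^{-1}h(v),\qquad\phi_{t,z}(v)=(1+2t(R^0)^*T_v)^{-1}g_{t,z}.
\end{equation}
The first is defined for $v\in L^\infty\cap M^{\infty,2}$, the second for every $v\in L^\infty$.

\begin{proposition}\label{envelope}
Assume \eqref{adm}, let $v\in M^{\infty,2}$ and write $\psi=\psi_{t,z}(v)$.
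\begin{itemize}
\item[(1)] $\frac23\|h(v)\|\leq\|\psi\|\leq2\|h(v)\|\lesssim y^{-1/2}\|v\|_{M^{\infty,2}}$.
\item[(2)] If $\|v\|_M\leq N$, there is a sequence $c$, independent of $x_0$, such that
\[
\|Q_k\psi\|\leq c_k,\qquad\|c\|_{\ell^1}\lesssim y^{-1/2}\|v\|_M.
\]
If also $v\in M_m$ and $|t|\leq T$, then $\|c\|_{\ell^1_m}$ is bounded in terms of $m$, $T$ and $\|v\|_{M_m}$.
\item[(3)] If $v_n\to v$ a.e., $\|v_n\|_{L^\infty}\leq N$ and $(\sup_na_j(v_n))_j\in\ell^2$, then $\psi_{t,z}(v_n)\to\psi$ in $L^2$.
\end{itemize}
\end{proposition}
\begin{proof}
Part (1) follows from $\|2tR^0T_v\|\leq1/2$ and Lemma \ref{free}.

The same lemma gives $\|Q_kh(v)\|\leq b_k:=Cy^{-1/2}\sum_je^{-|k-j|}a_j(v)$. By \eqref{toeplitz} and \eqref{r},
\[
\|Q_k\,2tR^0T_v\,Q_l\|\leq\gamma_{k-l},\qquad\gamma=2|t|\,r*\alpha,\qquad\|\gamma\|_{\ell^1}\leq\frac{12|t|N}{y}\leq\frac12.
\]
So we can take $c=\sum_{n\geq0}\gamma^{*n}*b$. Its norm in $\ell^1$ is at most $2\|b\|_{\ell^1}$. By \eqref{tame}, the $n$-th term has norm $O((n+1)^{\nu+1}2^{-n})$ in $\ell^1_m$, with a constant of the stated kind. This proves (2).

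In (3), the functions $\Box_j(v_n-v)$ and their derivatives tend to zero pointwise and boundedly. Hence $\|\cR\Box_j(v_n-v)\|\to0$ for every $j$, by the first inequality in \eqref{free1}. By the second one and dominated convergence, this also holds in $\ell^2$ with respect to $j$. Then \eqref{free2} gives $h(v_n)\to h(v)$. Since $T_{v_n}\to T_v$ strongly, we can pass to the limit in the Neumann series.
\end{proof}

The link with the equation is as follows. Let $K_{t,y}$ be the function with Fourier transform $e^{it\xi|\xi|-y|\xi|}$. After the dilation $\xi\mapsto\xi/y$ this symbol is bounded in $H^1(\R)$, because $|t|\leq y^2$. Hence $\|K_{t,y}\|_{L^1}\lesssim1$.

\begin{proposition}\label{link}
Let $u$ be a smooth solution and assume \eqref{adm} with $v=u_0$. Write $\psi=\psi_{t,z}(u_0)$ and $\theta_z=\Pi(u(t)/(x-z))$. Then
\begin{gather}
W(t)\psi=\theta_z,\qquad W(t)\phi_{t,z}(u_0)=g_z,\label{Wpsi}\\
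u(t,x)=\cP u(t)(z)+2\re\big[(x-z)\theta_z(x)\big],\label{recover}\\
\cP u(t)(z)=K_{t,y}*u_0(x_0)-4t\re\la u_0\psi,g_{t,z}\ra.\label{formula}
\end{gather}
In particular,
\begin{equation}\label{low}
|\cP u(t)(z)|\lesssim\|u_0\|_{L^\infty}+\|u_0\|_{M^{\infty,2}}.
\end{equation}
\end{proposition}
\begin{proof}
By Proposition \ref{lax}\,(3), $W(t)R=(G-z)^{-1}W(t)$. We apply this to $\Pi u_0$, noting that $R\Pi u_0=\psi$. Proposition \ref{lax}\,(2) and \eqref{resG} then give $W(t)\psi=\theta_z$. Formula \eqref{recover} follows from the last expression in \eqref{resG}.

For $f\in L^2_+$, by \eqref{trace}, Proposition \ref{lax}\,(4) and \eqref{R},
\[
\la W(t)f,g_z\ra=\frac1{2\pi i}I_+Rf=\la(1+2tT_{u_0}R^0)^{-1}f,g_{t,z}\ra=\la f-2tT_{u_0}Rf,g_{t,z}\ra.
\]
The third expression equals $\la f,\phi_{t,z}(u_0)\ra$, which completes the proof of \eqref{Wpsi}. Taking $f=\Pi u_0$ in the last expression, and then twice the real part, gives \eqref{formula}. Finally, by Proposition \ref{envelope}\,(1) the last term in \eqref{formula} is $O(|t|Ny^{-1}\|u_0\|_{M^{\infty,2}})$, and $|t|N\leq y$.
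\end{proof}

\section{Proofs of the main results (Theorems \ref{main}--\ref{ap})}
We begin with bounds for smooth solutions which do not depend on their decay.

\subsection{A priori estimates}
\begin{theorem}\label{apriori}
Smooth solutions satisfy \eqref{sup} and \eqref{Mgrowth}. For every weight $m$ and $T>0$, the quantity $\sup_{|t|\leq T}\|u(t)\|_{M_m}$ is bounded in terms of $m$, $T$ and an upper bound for $\|u_0\|_{M_m}$.
\end{theorem}
\begin{proof}
Fix $t$ and $N\geq\|u_0\|_M$, and set
\[
y=1+|t|(1+24N),\qquad\Lambda=1+\|u(t)\|_{L^\infty}.
\]
Let $c$ be given by Proposition \ref{envelope} for $v=u_0$, and let $d=\mu^{u_0}*c$. By Proposition \ref{lax}\,(1), \eqref{Wpsi} and Lemma \ref{diag}, for every $x_0$ we have
\begin{equation}\label{key}
\|E_k^{u(t)}\theta_z\|=\|E_k^{u_0}\psi_{t,z}(u_0)\|\leq d_k,\qquad\|d\|_{\ell^1}\leq C_Ny^{-1/2}.
\end{equation}

\emph{The sup norm.} If $f$ is in the range of $E_k^{u(t)}$, then $\|(D-k)f\|\leq\Lambda\|f\|$, so
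\[
\|f\|_{L^\infty}^2\leq\|f\|\,\|(D-k)f\|\leq\Lambda\|f\|^2.
\]
Summing over $k$ gives $\|\theta_z\|_{L^\infty}\leq C_N\Lambda^{1/2}y^{-1/2}$. We now take $x=x_0$ in \eqref{recover} and use \eqref{low}. Since $x_0$ is arbitrary,
\[
\Lambda\leq C_N\big(1+y^{1/2}\Lambda^{1/2}\big).
\]
As $\Lambda$ is finite, we conclude that $\Lambda\leq C_N(1+|t|)$.

The dependence on the datum in \eqref{sup} follows by scaling. For $\kappa\geq1$ the function $(\Box_ju_0)(\cdot/\kappa)$ has spectrum in an interval of length at most $2$, whence $\|u_0(\cdot/\kappa)\|_M\lesssim\|u_0\|_M$. If $\kappa$ is a large constant times $N_0$, the solution $\kappa^{-1}u(t/\kappa^2,x/\kappa)$ therefore falls under the case $N=1$. This gives $\|u(t)\|_{L^\infty}\lesssim\kappa(1+\kappa^2|t|)$.

\emph{The norm in $M$.} By \eqref{key},
\[
\|Q_l\theta_z\|\leq\tilde d_l,\qquad\tilde d=\mu^{u(t)}*d.
\]
Let $j\geq1$. We have $\Box_ju(t)=\Box_j\Pi u(t)$ and $\Box_j1=0$. Hence \eqref{resG} gives $\Box_ju(t)=\Box_j[(x-z)\theta_z]$. The value of this function at $x_0$ is the inner product of $\theta_z$ with a function of norm $O(y)$ and spectrum in $[j-1,j+1]$. Since $\tilde d$ does not depend on $x_0$, we get
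\[
a_{\pm j}(u(t))\lesssim y(\tilde d_{j-1}+\tilde d_j).
\]
Also $a_0(u(t))\lesssim\Lambda$. Thus, for any weight $m$,
\begin{equation}\label{back}
\|u(t)\|_{M_m}\leq C(m)\big(\Lambda+y\,\|\mu^{u(t)}*d\|_{\ell^1_m}\big).
\end{equation}
For $m\equiv1$, the bounds \eqref{mu1} and \eqref{key} turn this into
\[
\|u(t)\|_M\leq C_N(1+|t|)^{3/2}\log(2+\|u(t)\|_M),
\]
which implies \eqref{Mgrowth}.

\emph{Weighted norms.} Let $|t|\leq T$, and let constants depend on $m$, $T$ and a bound for $\|u_0\|_{M_m}$. We already control $\|u(t)\|_M$ and $\|\mu^{u(t)}\|_{\ell^1}$. Proposition \ref{envelope} and Lemma \ref{diag}, applied to $u_0$, control $\|d\|_{\ell^1_m}$. Hence \eqref{back}, \eqref{tame} and \eqref{mum} give, for all integers $J\geq C$,
\[
\|u(t)\|_{M_m}\leq C\big(1+\|\mu^{u(t)}\|_{\ell^1_m}\big)\leq C\big(m(J)+J^{-1}\|u(t)\|_{M_m}\big).
\]
The left-hand side is finite because $u(t)\in H^\infty$, and it suffices to take $J$ large.
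\end{proof}

\subsection{Proof of Theorem \ref{unique}}
By the symmetry $u(t,x)\mapsto u(-t,-x)$ we may work on $[0,T]$. Let $N$ be strictly larger than the sup norms of both solutions on $[0,T]\times\R$. Fix $z$ with $y\geq1+T(1+24N)$. For $0\leq\tau\leq T$ and real $v$ with $\|v\|_{L^\infty}<N$, put
\[
\rho_v=(L_v+2N)^{-1},\qquad\phi=\phi_{\tau,z}(v),\qquad\Phi_\tau(v)=\la\rho_v\phi,\phi\ra.
\]
We shall prove that each of the two solutions satisfies
\begin{equation}\label{goal}
\la\rho_{u(t)}g_z,g_z\ra=\Phi_t(u_0),\qquad0<t\leq T.
\end{equation}
This suffices. Indeed $\la\rho_{u(t)}g_{z'},g_z\ra$ is holomorphic in $(z,\overline{z'})$, so it is determined by its values for $z'=z$ in an open set. The $g_z$ span a dense subspace of $L^2_+$. Hence $u_0$ determines $\rho_{u(t)}$, and so $T_{u(t)}$. It then determines $\cP u(t)(z)=4\pi y\la T_{u(t)}g_z,g_z\ra$, and finally $u(t)$.

\subsubsection{The gradient of $\Phi_\tau$}
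Let $R^0$ and $R$ be as in \eqref{R0} and \eqref{R} with $t=\tau$, and set $\omega=R\rho_v\phi$. The operators $\rho_v$, $R$ and the vector $\phi$ are given by Neumann series with ratio at most $1/2$. They are therefore differentiable with respect to $v\in L^\infty$. The derivatives of $\rho_v$ and $\phi$ in a real direction $f$ are $\rho_vT_f\rho_v$ and $-2\tau R^*T_f\phi$. Hence
\begin{equation}\label{grad}
d\Phi_\tau(v)f=\int f\,\Gamma_\tau(v)\,dx,\qquad\Gamma_\tau(v)=|\rho_v\phi|^2-4\tau\re(\phi\,\overline\omega).
\end{equation}
The series also show that $\phi$, $\rho_v\phi$ and $\omega$ are uniformly bounded in $L^2$. If $\tau_n\to\tau$ and $v_n\to v$ a.e., all the operators in the series converge strongly, so these three vectors converge in $L^2$. Therefore $\Phi_{\tau_n}(v_n)\to\Phi_\tau(v)$, and $\Gamma_{\tau_n}(v_n)\to\Gamma_\tau(v)$ in $L^1$.

For $\tau>0$ the gradient gains a derivative. We claim that
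\begin{equation}\label{H1}
\|\Gamma_\tau(v)\|_{H^1}\leq C\tau^{-2},\qquad\Gamma_\tau(v_n)\to\Gamma_\tau(v)\ \text{ in $H^1$ if $v_n\to v$ a.e.},
\end{equation}
with $C$ depending only on $N,T,z$. For the term $|\rho_v\phi|^2$ this follows from $(D+2N)\rho_v\phi=\phi+T_v\rho_v\phi$, since $H^1$ is an algebra.

For the other term, let $Z$ be the space of $f\in L^2(\R)$ such that $(x-2\tau D)f=f_1+c$ with $f_1\in L^2$ and $c\in\mathbb C$. We give it the norm $\|f\|+\|f_1\|+|c|$. Such an $f$ is in $H^1_{loc}$, and the derivative of $e^{-ix^2/4\tau}f$ has modulus $|f_1+c|/2\tau$. By the Sobolev inequality on unit intervals, $\|f\|_{L^\infty}\leq C\tau^{-1}\|f\|_Z$. The identity
\[
2\tau D(f\overline g)=f\,\overline{(x-2\tau D)g}-\overline g\,(x-2\tau D)f
\]
then gives $\|f\overline g\|_{H^1}\leq C\tau^{-2}\|f\|_Z\|g\|_Z$.

Now $\phi=g_{\tau,z}-2\tau(R^0)^*T_v\phi$, where $(R^0)^*$ is the restriction of $(x-2\tau D-\bar z)^{-1}$ to $L^2_+$. Also $\omega=R^0q$, with $q=\rho_v\phi-2\tau T_v\omega$. Using \eqref{resG} and $e^{-i\tau D^2}1=1$, we obtain
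\[
(x-2\tau D-\bar z)\phi=\frac i{2\pi}-2\tau T_v\phi,\qquad(x-2\tau D-z)\omega=q-\la q,g_{\tau,z}\ra.
\]
Hence $\phi$ and $\omega$ are bounded in $Z$, and they converge in $Z$ when $v_n\to v$ a.e. This proves \eqref{H1}.

\subsubsection{Smooth approximate solutions}
Write $\cN(v)=\partial_x(|D|v-v^2)$. If $v\in H^\infty$, Proposition \ref{lax}\,(1) and \eqref{Wpsi} give
\[
\Phi_\tau(v)=\la(L_{\cU_\tau v}+2N)^{-1}g_z,g_z\ra.
\]
So $\Phi_{\tau+s}(v)=\Phi_\tau(\cU_sv)$ for $0<\tau<T$ and small $s$. Differentiating at $s=0$,
\[
\partial_\tau\Phi_\tau(v)=\int\cN(v)\Gamma_\tau(v)\,dx.
\]
Now let $s\mapsto v(s)$ be Lipschitz with values in $H^n$ for every $n$, with $\|v(s)\|_{L^\infty}<N$. By the last formula, \eqref{grad}, and the boundedness and continuity of $\Gamma$ in $L^1$, the function $s\mapsto\Phi_{t-s}(v(s))$ is Lipschitz and obeys the chain rule a.e. Thus, for $0<t'<t$,
\begin{equation}\label{forced}
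\Phi_{t-t'}(v(t'))-\Phi_t(v(0))=\int_0^{t'}\la F(s),\Gamma_{t-s}(v(s))\ra\,ds,\qquad F=\partial_sv-\cN(v).
\end{equation}

\subsubsection{Truncation of a bounded solution}
Let $\zeta$ be smooth and nondecreasing, equal to $0$ for $x\leq0$ and to $1$ for $x\geq1$. Put $\chi_n(x)=\zeta(x+n)-\zeta(x-n)$. It matters here that the transition regions have fixed length. The function $v_n=\chi_nu$ satisfies $\partial_sv_n-\cN(v_n)=F_n$, where
\[
F_n=[\chi_n,\partial_x|D|]u+\partial_x\big((\chi_n^2-\chi_n)u^2\big)+\chi_n'u^2.
\]

We claim that $F_n(s)$ is bounded in $H^{-1}$, uniformly in $n$ and $s$. This is clear for the last two terms. For the first, by translation invariance it is enough to show that $[\zeta,\partial_x|D|]$ maps $L^\infty$ to $H^{-1}$. On the Fourier side this commutator has kernel
\[
\frac1{2\pi}\widehat{\zeta'}(\xi-\eta)\frac{\eta|\eta|-\xi|\xi|}{\xi-\eta},
\]
and the quotient is bounded by $2|\xi|+|\xi-\eta|$. By Young's inequality it maps $L^2$ to $H^{-1}$. This takes care of bounded functions supported in $[-2,2]$. If $w\in L^\infty$ is supported in $x\geq2$, or in $x\leq-2$, the commutator applied to $w$ is $(\zeta-1)\partial_x|D|w$, or $\zeta\,\partial_x|D|w$, respectively. Off the diagonal the kernel of $\partial_x|D|$ is a multiple of $(x-x')^{-3}$. These functions are therefore bounded by $C(1+|x|)^{-2}\|w\|_{L^\infty}$, and the claim follows.

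For $\varphi\in C_0^\infty$ and large $n$, the pairing of $F_n(s)$ with $\varphi$ is $-\int u(1-\chi_n)|D|\varphi'\,dx$, which tends to zero. Hence $F_n(s)\to0$ weakly in $H^{-1}$ for every $s$.

Let $J_\delta$ be a nonnegative Friedrichs mollifier. Then \eqref{forced} applies to $v=J_\delta v_n$, with
\[
F=J_\delta F_n+\partial_x\big((J_\delta v_n)^2-J_\delta(v_n^2)\big).
\]
Fix $n$. Since $v_n(s)$ is bounded in $L^2\cap L^\infty$, as $\delta\to0$ we have $F(s)\to F_n(s)$ in $H^{-1}$, boundedly in $s$. Also $J_\delta v_n(s)\to v_n(s)$ a.e. In \eqref{forced} we have $t-s\geq t-t'>0$. So \eqref{H1} and dominated convergence show that \eqref{forced} holds for $v_n$ and $F_n$.

Next let $n\to\infty$. By \eqref{H1}, $\Gamma_{t-s}(v_n(s))$ converges strongly in $H^1$, while $F_n(s)\to0$ weakly in $H^{-1}$. Both are bounded uniformly in $n$ and $s\leq t'$. We obtain
\[
\Phi_{t-t'}(u(t'))=\Phi_t(u_0),\qquad0<t'<t.
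\]

It remains to let $t'\uparrow t$. By \eqref{psiphi}, $\phi_{t-t',z}(u(t'))\to g_z$ in $L^2$. The functions $f_{t'}=\rho_{u(t')}g_z$ are bounded in $H^1$. If a subsequence converges weakly to $f$, it also converges locally uniformly. Since $u(t')\to u(t)$ weak-$*$, it follows that $u(t')f_{t'}\to u(t)f$ weakly in $L^2$. Hence $(L_{u(t)}+2N)f=g_z$. Thus $f_{t'}\to\rho_{u(t)}g_z$ weakly, and \eqref{goal} follows.\qed

\subsection{Proof of Theorem \ref{main}}
We start with a remark on compactness. The operators $\Box_k\partial_x$ and $\Box_k\partial_x|D|$ have integrable kernels. So, if $u$ is a bounded solution, $\Box_ku$ is Lipschitz on $[-T,T]\times\R$, with a constant depending only on $k$ and $\sup|u|$.

Consider a family of solutions which is bounded in $M_{m'}$ for $|t|\leq T$, where $m'/m\to\infty$. The series $\sum_km(k)a_k(u(t))$ then have uniformly small tails. Hence these solutions belong to $C([-T,T],M_m)$ and are equicontinuous on $[-T,T]\times\R$. Every sequence in the family has a locally uniformly convergent subsequence. Its limit satisfies \eqref{weak} by dominated convergence, and it obeys the same bounds by Fatou's lemma.

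\subsubsection{Existence}
By \eqref{better}, $u_0\in M_{m'}$ for some such $m'$. By \eqref{approx2}, the data \eqref{approx} are bounded in $M_{m'}$. Their norms in $M$ and $M_m$ are bounded by multiples of those of $u_0$. We apply Theorem \ref{apriori} and the above remark to $\cU_tu_{0,n}$, with a diagonal argument in $T$. This gives a solution $u\in C(\R,M_m)$ with all the stated bounds. By Theorem \ref{unique} it depends neither on the subsequence nor on the weight.

\subsubsection{Continuous dependence}
We prove the following stronger property.

\smallskip\noindent
$(*)$ \emph{On bounded subsets of $M_{m'}$, where $m'/m\to\infty$, the map $u_0\mapsto u$ is uniformly continuous from the $L^\infty$ norm to $C([-T,T],M_m)$.}
\smallskip

A convergent sequence in $M_m$, together with its limit, is a compact set. So $(*)$ and \eqref{better} give the continuity asserted in the theorem.

Let $u_n$ and $\tilde u_n$ be solutions with data bounded in $M_{m'}$ and $\|u_n(0)-\tilde u_n(0)\|_{L^\infty}\to0$. Since the tails are uniformly small, it suffices to show that $u_n-\tilde u_n\to0$ uniformly on $[-T,T]\times\R$. Otherwise, along a subsequence,
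\[
|u_n(t_n,x_n)-\tilde u_n(t_n,x_n)|\geq\varepsilon>0,\qquad t_n\to t_*.
\]
After a translation we can assume $x_n=0$. Along a further subsequence, $u_n$ and $\tilde u_n$ converge locally uniformly to bounded solutions. These have the same datum and different values at $(t_*,0)$, which contradicts Theorem \ref{unique}.\qed

\subsection{Proof of Theorem \ref{ap}}
By \eqref{better}, the translates of $u_0$ form a bounded set in $M_{m'}$ for some unbounded weight $m'$. Hence, by $(*)$, for all $\varepsilon,T>0$ there is $\delta>0$ such that
\begin{equation}\label{periods}
\|u_0(\cdot+\ell)-u_0\|_{L^\infty}<\delta\ \Longrightarrow\ \sup_{|t|\leq T}\|u(t,\cdot+\ell)-u(t)\|_{L^\infty}<\varepsilon.
\end{equation}
So the $\varepsilon$-almost periods of $u(t)$ are relatively dense, and $u(t)$ is almost periodic. Moreover, this inclusion between sets of almost periods is the classical criterion for the frequency module of $u(t)$ to be contained in that of $u_0$ \cite[Chapter 4]{fink}. Solving backwards from time $t$ gives the opposite inclusion.

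In the quasi-periodic case, the hypothesis of \eqref{periods} holds whenever $\lambda\ell$ is close to $0$ in $\mathbb T^d$. Since also $u\in C(\R,L^\infty)$, the map $(t,\lambda x)\mapsto u(t,x)$ is well defined and uniformly continuous on a dense subset of $[-T,T]\times\mathbb T^d$. Its continuous extension is $U$.\qed

\section{Rougher initial data}
If one only asks for a bound on the local mass, the summability of the frequency blocks can be relaxed to square summability. The space $L^\infty\cap M^{\infty,2}$ contains $C_b^r(\R)$ for $r>1/2$, since $a_k(f)\lesssim(1+|k|)^{-r}\|f\|_{C^r_b}$. It also contains the Heaviside function, and all finite sums of bounded measurable periodic functions with arbitrary periods.

\begin{theorem}\label{rough}
For real $u_0\in L^\infty$, let $u_n$ be the smooth solutions with data \eqref{approx}.
\begin{itemize}
\item[(1)] If $u_0\in M^{\infty,2}$, then $u_n(t)$ converges in $L^2_{loc}$ for every $t\in\R$. The limit $u$ is a global solution of \eqref{BO}, and
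\[
\sup_{t,x_0\in\R}\ \frac1{1+|t|}\int_{|x-x_0|\leq1+|t|}u(t,x)^2\,dx\leq C\big(\|u_0\|_{L^\infty},\|u_0\|_{M^{\infty,2}}\big).
\]
\item[(2)] There is a real $u_0\in C^{1/2}_b(\R)$ such that $\|u_n(1)\|_{L^2_{ul}}\to\infty$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $N\geq\sup_n\|u_{0,n}\|_{L^\infty}$ and $y=1+|t|(1+24N)$. Denote by $W_n$, $\psi_n$ and $\theta_n=W_n\psi_n$ the objects of Proposition \ref{link} for $u_n$ at time $t$.

(1) By \eqref{approx2} and Proposition \ref{envelope}\,(1), $\|\theta_n\|\leq Cy^{-1/2}$. Then \eqref{recover} and \eqref{low} give
\begin{equation}\label{mass}
\int_{|x-x_0|\leq y}u_n(t,x)^2\,dx\leq Cy,
\end{equation}
uniformly in $n$, $t$ and $x_0$.

Fix $t$ and $z$. By Proposition \ref{envelope}\,(3), $\psi_n$ converges in $L^2$. Given $\varepsilon>0$, choose $f\in H^1_+$ with $\|\psi_n-f\|\leq\varepsilon$ for large $n$, and put $f_n=W_nf$. Then $\|\theta_n-f_n\|\leq\varepsilon$ for large $n$, and $\|L_{u_n(t)}f_n\|=\|L_{u_{0,n}}f\|$ is bounded. By \eqref{mass} and the Sobolev inequality on unit intervals,
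\[
\|u_n(t)f_n\|^2\leq C\|f_n\|\,\|f_n\|_{H^1}.
\]
Hence $\|f_n\|_{H^1}\leq C+C\|f_n\|_{H^1}^{1/2}$, and $f_n$ is bounded in $H^1$. Since $\varepsilon$ is arbitrary, $\theta_n$ is precompact in $L^2_{loc}$. By \eqref{recover} and \eqref{low}, so is $u_n(t)$.

By Proposition \ref{envelope}\,(3) we can pass to the limit in \eqref{formula}, for every $z$ with large imaginary part. All the limit points of $u_n(t)$ thus have the same Poisson integral, and the whole sequence converges. Finally, \eqref{mass} gives the stated estimate and allows us to pass to the limit in \eqref{weak}.

(2) Take $f\in\cS(\R)$ with spectrum in $[0,1]$ and $f(0)\neq0$. We superpose wave packets which all reach the origin at time $1$:
\[
u_0=2\re\sum_{j\geq1}j^{-1/2}e^{-iD^2}(e^{ijx}f)=2\re\sum_{j\geq1}j^{-1/2}e^{i(jx-j^2)}(e^{-iD^2}f)(x-2j).
\]
On $[x_0-1,x_0+1]$ the $j$-th term has $C^{1/2}$ norm $O((1+|x_0-2j|)^{-2})$. Hence $u_0\in C_b^{1/2}$.

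Suppose that $u_n(1)$ is bounded in $L^2_{ul}$ along a subsequence, and fix $z$ as above with $t=1$. Then $\theta_n=\Pi(u_n(1)/(x-z))$ is bounded in $L^2$. By Proposition \ref{envelope}\,(1), so is $h(u_{0,n})=\Pi\cR u_{0,n}$. Since $u_{0,n}\to u_0$ in $\cS'$, the Fourier transform of $(x-z)^{-1}e^{iD^2}u_0$ is square integrable on $(0,\infty)$.

On the other hand, the complex conjugate terms in $u_0$ do not contribute on this half-line. With $b=f/(x-z)\in\cS(\R)$, that Fourier transform is therefore
\[
\sum_{j\geq1}j^{-1/2}\,\widehat b(\xi-j)=\xi^{-1/2}\sum_{j\in\Z}\widehat b(\xi-j)+O(\xi^{-3/2}),\qquad\xi\to+\infty.
\]
The last sum is periodic, with mean $2\pi b(0)\neq0$. So this function is not in $L^2(0,\infty)$, a contradiction.
\end{proof}

\begin{remark}
The proof shows that the explicit formula \eqref{formula} remains valid, for large $y$, for the solutions of Theorems \ref{main} and \ref{rough}. Those of Theorem \ref{rough} need not be bounded. In that case Theorem \ref{unique} does not apply, and we make no claim of uniqueness among all weak solutions.
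\end{remark}

\end{document}
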